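\documentclass[10pt,conference]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\DeclarePairedDelimiter{\ceil}{\lceil}{\rceil}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\df}{\langle}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\Define}[1]{\textbf{#1}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{A characterisation of the projection lattices of\\ properly infinite von Neumann algebras}
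\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The projections of a von Neumann algebra form an orthomodular lattice, and it is an old problem of quantum logic to say which lattices arise in this way. The classical coordinatisation theorems need either modularity, or atoms and the covering law. The projection lattice of a type~III algebra has none of these.

We solve the problem for properly infinite algebras. We define in lattice terms what it means for an element to be a \emph{half}, and show that any orthomodular lattice with a half is the projection lattice of a ring with involution. A complete orthomodular lattice is the projection lattice of a properly infinite real AW$^*$-algebra if and only if its top element is the join of three orthogonal halves. No scalars are assumed: the real numbers and the norm are forced by the existence of countable joins. The von Neumann algebras are singled out by having enough measures, and the complex ones by one automorphism. As a consequence we also obtain a characterisation of infinite-dimensional Hilbert space that does not assume the covering law.
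\end{abstract}

\section{Introduction}

Birkhoff and von Neumann proposed that a quantum system be described by its lattice of propositions~\cite{bvn}. The systems that physicists use come from von Neumann algebras, whose projections form a complete orthomodular lattice. Most complete orthomodular lattices have nothing to do with operators, and so one would like to know which properties distinguish those that do~\cite{holland70,kalmbach}.

There are two classical answers, each for a special class of algebras. Von Neumann coordinatised complemented \emph{modular} lattices by rings~\cite{vn60}, and used this to characterise the finite factors, taking a transition probability as additional structure~\cite{vn81}. For lattices with enough \emph{atoms} and the covering law, Piron obtained a Hermitian space over a division ring~\cite{piron}, and Sol\`er's theorem tells us when this is a Hilbert space~\cite{soler,holland95}. This settles the type~I factors. Both answers go through projective geometry, and neither applies to algebras of type II$_\infty$ or~III.

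For general algebras, the characterisations we know of start from more than a lattice, for instance from a convex state space~\cite{as03}. The lattice, suitably enriched, is known to determine the algebra~\cite{hr14,hl19}, but this does not say which lattices occur. Finally, Foulis showed that \emph{every} orthomodular lattice is the lattice of closed projections of a semigroup with involution~\cite{foulis}. What that semigroup lacks is addition, and after that, the real numbers.

Our starting point is a result of Westerbaan, Westerbaan and van de Wetering on abstract probabilities~\cite{www}. They showed that an effect monoid in which $1$ can be halved, and in which increasing sequences have suprema, is the unit interval of a commutative C$^*$-algebra. In their proof, repeated halving supplies the dyadic numbers, a geometric series supplies division, and infinitesimals vanish because an infinite sum absorbs a shift. In this paper we carry out the same plan for orthomodular lattices.

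The main obstacle is that a lattice comes with no bi-additive multiplication. We overcome it by choosing the right notion of a half. Informally, $e$ is a half when the system splits into a copy of itself and a qubit, and $e$ is one of the states of this qubit. Repeated halving then gives infinitely many commuting qubits. Each can be used as an interferometer: perform one sequence of tests in the first arm, another in the second, and look at the dark port. In Hilbert space this produces the difference of two operators. We show that it obeys the laws of subtraction in every orthomodular lattice, and this gives us a ring. When $1$ is the sum of \emph{three} halves the ring contains a shift, and countable joins then turn its bounded part into a C$^*$-algebra.

The interferometer is the familiar circuit for linear combinations of operators~\cite{cw12}, and our proof of the group laws is a form of the Eckmann--Hilton argument~\cite{eh62}. A related passage from projective to linear structure, for categories, is due to Tull~\cite{tull}. To our knowledge the coordinatisation theorem and the resulting characterisations are new.

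\section{Preliminaries}\label{sec:prelim}

We recall the structures involved. The facts in this section that are stated without proof are standard; see~\cite{kalmbach,berberian,li}.

\begin{definition}
An \Define{orthomodular lattice} (OML) is a bounded lattice with an order-reversing involution $x\mapsto x^\perp$ such that $x\wedge x^\perp=0$, and $y=x\vee(y\wedge x^\perp)$ whenever $x\leq y$. We write $x\perp y$ for $x\leq y^\perp$. An OML is \Define{$\omega$-complete} when it has countable joins. Elements $x,y$ \Define{commute} when $x=(x\wedge y)\vee(x\wedge y^\perp)$. The \Define{Sasaki projection} onto $p$ is the map $\phi_p(x)\equiv p\wedge(p^\perp\vee x)$.
\end{definition}

Commutation is symmetric. The elements that commute with a given set form a subalgebra, and pairwise commuting elements generate a Boolean subalgebra. Each interval $[0,z]$ is an OML, and $x\mapsto x\wedge z$ is a homomorphism from the commutant of $z$ to $[0,z]$. A homomorphism that sends only $0$ to $0$ is injective. We have $\phi_p(x)=0$ iff $p\perp x$. If $p$ and $q$ commute, then $\phi_p\phi_q=\phi_{p\wedge q}$.

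\begin{definition}
A \Define{Rickart $*$-ring} is a unital ring $A$ with involution in which for each $a$ there is a projection $\ceil{a}$, its \Define{ceiling}, such that
\[ ba=0\iff b\ceil{a}=0\qquad\text{for all }b\in A. \]
Its projections form an OML, denoted $P(A)$. We call $A$ \Define{properly infinite} when it contains $s,t$ with $s^*s=t^*t=1$ and $s^*t=0$.
\end{definition}

In a Rickart $*$-ring, $x^*x=0$ implies $x=0$. Projections commute in $P(A)$ iff they commute in $A$. Each corner $eAe$ is a Rickart $*$-ring with projection lattice $[0,e]$. If $p_nx=0$ for all $n$, then $(\bigvee_np_n)x=0$ whenever this join exists, and likewise on the other side.

\begin{definition}
A (unital) \Define{real C$^*$-algebra} is a real Banach $*$-algebra in which $\norm{x^*x}=\norm{x}^2$ and $1+x^*x$ is invertible for all~$x$. It is a \Define{real Rickart C$^*$-algebra} when it is a Rickart $*$-ring, and a \Define{real AW$^*$-algebra} when moreover its projection lattice is complete. It is a \Define{real von Neumann algebra} when its complexification is a von Neumann algebra.
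\end{definition}

The projection lattice of a real Rickart C$^*$-algebra is $\omega$-complete, with $\bigvee_np_n=\ceil{\sum_n2^{-n}p_n}$. Its \Define{simple} elements, the self-adjoint elements with finite spectrum, are dense among the self-adjoint elements.

We now come to the notion this paper is about.

\begin{definition}\label{def:half}
A \Define{qubit} in an OML $L$ is a pair $(e,d)$ with
\[ e\wedge d\ =\ e\wedge d^\perp\ =\ e^\perp\wedge d\ =\ e^\perp\wedge d^\perp\ =\ 0. \]
An element commutes with the qubit when it commutes with $e$ and $d$. We call $e\in L$ a \Define{half} when
\begin{enumerate}
\item there is a qubit $(e,d)$ such that each $x\leq e$ equals $y\wedge e$ for some $y$ commuting with $(e,d)$, and
\item $[0,e]\cong L$ as OMLs.
\end{enumerate}
We say that $L$ \Define{has three halves} when $1=e_1\vee e_2\vee e_3$ for pairwise orthogonal halves $e_1,e_2,e_3$.
\end{definition}

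\begin{example}\label{ex:half}
Let $M$ be a real Rickart C$^*$-algebra with isometries $u,v$ such that $uu^*+vv^*=1$. These identify $M$ with $M_2(M)$. Put
\[ e\equiv uu^*=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad d\equiv\tfrac12\begin{pmatrix}1&1\\1&1\end{pmatrix}. \]
If $x\leq e\wedge d$, then $x=xedex=\frac12x$, so $x=0$. The other three meets vanish in the same way. A projection $x\leq e$ is of the form $\mathrm{diag}(p,0)$ with $p\in P(M)$, and we can take $y=\mathrm{diag}(p,p)$. So $e$ is a half of $P(M)$.
\end{example}

\begin{definition}
A \Define{measure} on a complete OML $L$ is a map $\mu\colon L\to[0,1]$ with $\mu(1)=1$ and $\mu(\bigvee_ip_i)=\sum_i\mu(p_i)$ for every orthogonal family. We say $L$ has \Define{enough measures} when for each $p\neq0$ there is a measure with $\mu(p)>0$.

A \Define{quarter turn} about $e\in L$ is an automorphism $\sigma$ of $L$ with $\sigma^4=\mathrm{id}$, such that $\sigma$ fixes every element that commutes with $e$, and $\sigma^2$ fixes no other element.
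\end{definition}

\section{Overview}

We will prove the following three theorems.

\begin{theorem*}
An OML with a half is isomorphic to $P(A)$ for a Rickart $*$-ring $A$ (see Theorem~\ref{thm:ring}).
\end{theorem*}

\begin{theorem*}
An OML is the projection lattice of a properly infinite real Rickart C$^*$-algebra iff it is $\omega$-complete and has three halves. It is that of a properly infinite real AW$^*$-algebra iff it is complete and has three halves (see Theorem~\ref{thm:main}).
\end{theorem*}

\begin{theorem*}
An OML is the projection lattice of a properly infinite von Neumann algebra iff it is complete and has three halves, enough measures, and a quarter turn about some half (see Theorem~\ref{thm:vn}).
\end{theorem*}

Two consequences are:
\begin{itemize}
\item The projection lattices of arbitrary von Neumann algebras are exactly the intervals $[0,p]$ of the lattices in the third theorem.
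\item An irreducible complete OML with an atom and three halves is the lattice of closed subspaces of a real, complex or quaternionic Hilbert space.
\end{itemize}

Section~\ref{sec:basic} contains some lemmas on qubits and Rickart $*$-rings. In Section~\ref{sec:words} we introduce the interferometer and derive its laws, and in Section~\ref{sec:ring} we use these to build a ring. In Section~\ref{sec:three} we show that three halves make the ring properly infinite. Countable joins enter in Section~\ref{sec:norm}, where we obtain the norm. Section~\ref{sec:measures} deals with measures and complex scalars. We put the pieces together in Section~\ref{sec:main}, and close with some questions in Section~\ref{sec:conclusion}.

\section{Basic results}\label{sec:basic}

\begin{lemma}\label{lem:faithful}
If $x$ commutes with a qubit $(e,d)$ and $x\wedge e=0$, then $x=0$.
\end{lemma}
\begin{proof}
Since $e\vee d=1$, we have $x=(x\wedge e)\vee(x\wedge d)\leq d$. In the same way $x\leq d^\perp$.
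\end{proof}

\begin{lemma}\label{lem:tower}
Let $L$ be an OML with a half. There is a chain of OMLs $L=L_0\subseteq L_1\subseteq\dotsb$ with qubits $q_k=(e_k,d_k)$ in $L_k$ such that $q_k$ commutes with $L_{k-1}$. Moreover, writing $\varepsilon_k\equiv e_1\wedge\dots\wedge e_k$, each $x\leq\varepsilon_k$ in $L_k$ equals $\ell\wedge\varepsilon_k$ for some $\ell\in L$.
\end{lemma}
\begin{proof}
Let $(e,d)$ be as in Definition~\ref{def:half} and let $C$ be its commutant. The homomorphism $y\mapsto y\wedge e\colon C\to[0,e]$ is surjective by assumption and injective by Lemma~\ref{lem:faithful}. So $C\cong L$. Given $L_{k-1}\cong L$, we may therefore take $L_k$ to be a copy of $L$ in which $L_{k-1}$ plays the role of $C$ and $q_k$ that of $(e,d)$.

If $x\leq\varepsilon_k$ in $L_k$, then $x=y\wedge e_k$ for some $y\in L_{k-1}$. We may replace $y$ by $y\wedge\varepsilon_{k-1}$, and the last claim follows by induction.
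\end{proof}

The next two lemmas are well known. The first constructs the projection onto the graph of an element.

\begin{lemma}\label{lem:graph}
Let $e\perp f$ be projections of a Rickart $*$-ring $A$, and let $x\in fAe$. Then $e+x^*x$ has an inverse $c$ in $eAe$, and there is a projection $p\leq e+f$ with $epe=c$ and $fpe=xc$.
\end{lemma}
\begin{proof}
The element $j\equiv e+x$ is idempotent. Put $p\equiv\ceil{j}$ and $c\equiv epe$. From $(1-p)p=0$ and $(1-j)j=0$ we get $pj=j$ and $jp=p$. Hence $p=jpj^*=jcj^*$, which gives $p\leq e+f$ and $fpe=xc$. Furthermore $e=ej=epj=c\,j^*j=c(e+x^*x)$. Taking adjoints shows that $c$ is a two-sided inverse.
\end{proof}

\begin{lemma}\label{lem:cuntz}
Let $A$ be a properly infinite Rickart $*$-ring with $P(A)$ $\omega$-complete. Then $A$ contains isometries $u,v$ with $uu^*+vv^*=1$.
\end{lemma}
\begin{proof}
Let $s,t$ be isometries with $s^*t=0$. The projections $s^ntt^*s^{*n}$ with $n\geq0$ are orthogonal; call their join $f$. Conjugation by $s$ is an order isomorphism $P(A)\to[0,ss^*]$, so $sfs^*=f-tt^*$. Take $u\equiv sf+(1-f)$ and $v\equiv t$.
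\end{proof}

\section{Words and interference}\label{sec:words}

Foulis' semigroup consists of maps on the lattice. We need to perform a sequence of tests \emph{conditionally}, and it is not clear that this respects equality of maps. We therefore work with a monoid that has fewer relations.

\begin{definition}
For an OML $B$, let $W(B)$ be the monoid generated by the elements of $B$, subject to the relations that $1$ is the empty word and that
\[ p\,q\ =\ p\wedge q\qquad\text{whenever $p$ and $q$ commute.} \]
We call its elements \Define{words}. The letter $0$ is a zero of $W(B)$, and reversing words is an involution $F\mapsto F^*$. The monoid acts on $B$, with $p$ acting as $\phi_p$. The \Define{ceiling} $\ceil{F}\in B$ of a word is the image of $1$ under $F$.
\end{definition}

An inclusion $B\subseteq B'$ induces a homomorphism $W(B)\to W(B')$ that preserves ceilings. We leave it out of the notation, but we never assume that it is injective. By the next lemma it does reflect being zero.

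\begin{lemma}\label{lem:ceil}
For words $F,G$ we have $F=\ceil{F}F$. Hence $F=0$ iff $\ceil{F}=0$, and $GF=0$ iff $G\ceil{F}=0$.
\end{lemma}
\begin{proof}
For letters $p,q$, the element $n\equiv p^\perp\vee q$ commutes with both, so $pq=pnq=\phi_p(q)\,q$. If $F=\ceil{F}F$, it follows that $pF=p\ceil{F}F=\ceil{pF}F$, and so $\ceil{pF}pF=pF$. The first claim now follows by induction on length. For the last, note that $GF$ and $G\ceil{F}$ have the same ceiling.
\end{proof}

Let $B\subseteq B'$, and let $z\in B'$ commute with $B$. The map $p\mapsto p\vee z^\perp$ preserves $1$, commuting pairs, and their meets. So it induces a homomorphism
\[ W(B)\to W(B'),\qquad F\mapsto F^{[z]}, \]
which we read as `if $z$, then $F$'. Clearly $F^{[1]}=F$ and $0^{[z]}=z^\perp$.

\begin{lemma}\label{lem:control}
Let $F,G\in W(B)$, and let $y,z$ commute with $B$ and with each other.
\begin{enumerate}
\item $F^{[z]}z=zF^{[z]}=zF=Fz$.
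\item $(F^{[y]})^{[z]}=F^{[y\wedge z]}$.
\item If $y\perp z$, then $F^{[y]}G^{[z]}=G^{[z]}F^{[y]}$ and $F^{[y]}F^{[z]}=F^{[y\vee z]}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $y\perp z$, then for any $p,q\in B$ the letters $p\vee y^\perp$ and $q\vee z^\perp$ have orthogonal complements, so they commute. This proves the first half of point~3. The other identities then reduce to the case of a single letter $p$, where they hold in the Boolean algebra generated by $p$, $y$ and $z$.
\end{proof}

\begin{definition}
Let $B\subseteq B'$, and let $q=(e,d)$ be a qubit in $B'$ that commutes with $B$. The \Define{interference} of $F,G\in W(B)$ along $q$ is
\[ \df{F,G}_q\ \equiv\ e\,F^{[d]}\,G^{[d^\perp]}\,e^\perp\ \in\ W(B'). \]
We write $\alpha_q\equiv e\,d\,e^\perp$ and $q^\op\equiv(e^\perp,d)$.
\end{definition}

One should think of $\df{F,G}_q$ as $\alpha_q(F-G)$. Note that $\alpha_q$ commutes with every word over $B$.

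\begin{lemma}\label{lem:laws}
Let $F,G,H\in W(B)$ and $p\in B$.
\begin{enumerate}
\item $\df{F,0}_q=\alpha_qF$ and $\df{F,F}_q=0$.
\item $H\df{F,G}_q=\df{HF,HG}_q$ and $\df{F,G}_qH=\df{FH,GH}_q$.
\item $\df{1,p}_q=\alpha_q\,p^\perp$.
\item $\df{F,G}_q^*=\df{F^*,G^*}_{q^\op}$.
\item $\alpha_qF=0$ iff $Fe=0$ iff $F=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:control} throughout. For point~1 we have $\df{F,0}_q=eF^{[d]}de^\perp=eFde^\perp=\alpha_qF$, and $\df{F,F}_q=eFe^\perp=Fee^\perp=0$. Point~2 holds because $H$ commutes with $e$ and $e^\perp$, and $H=H^{[d]}H^{[d^\perp]}$.

For point~3 we let $p$ and $p^\perp$ control words in $e$ and $d$. Since $p^{[d^\perp]}=p\vee d=d^{[p^\perp]}$, we get
\begin{align*}
\df{1,p}_q\ &=\ e^{[p]}e^{[p^\perp]}\,d^{[p^\perp]}\,(e^\perp)^{[p]}(e^\perp)^{[p^\perp]}\\
&=\ (ee^\perp)^{[p]}\,\alpha_q^{[p^\perp]}\ =\ p^\perp\alpha_q^{[p^\perp]}\ =\ \alpha_q\,p^\perp.
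\end{align*}
Point~4 is immediate. For point~5, the definition of a qubit gives $\phi_d(e^\perp)=d$ and $\phi_e(d)=e$, so $\ceil{\alpha_q}=e$. By Lemma~\ref{lem:ceil}, $F\alpha_q=0$ iff $Fe=0$. The word $Fe=eF$ has ceiling $e\wedge\ceil{F}$, which by Lemma~\ref{lem:faithful} vanishes only if $\ceil{F}$ does.
\end{proof}

The following lemma is the heart of the construction. Its second identity says that it does not matter which qubit we use.

\begin{lemma}\label{lem:interchange}
Let $q,r$ be qubits that commute with $B$ and with each other. For $F,G,F',G'\in W(B)$ we have
\begin{gather}
\df[\big]{\df{F,G}_q,\df{F',G'}_q}_r=\df[\big]{\df{F,F'}_r,\df{G,G'}_r}_q,\label{eq:inter}\\
\alpha_r\df{F,G}_q=\alpha_q\df{F,G}_r.\label{eq:move}
\end{gather}
\end{lemma}
\begin{proof}
Write $q=(e,d)$ and $r=(f,c)$. Apply Lemma~\ref{lem:laws}(2) to $r$ and the subalgebra generated by $B$ and $q$, so as to move $e$ and $e^\perp$ out of the outer bracket on the left of~\eqref{eq:inter}. By Lemma~\ref{lem:control}(2) the result is
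\[ ef\;F^{[d\wedge c]}\,G^{[d^\perp\wedge c]}\,F'^{[d\wedge c^\perp]}\,G'^{[d^\perp\wedge c^\perp]}\;f^\perp e^\perp. \]
The four middle factors commute, as do $e$ and $f$, so the right-hand side gives the same word. For~\eqref{eq:move}, take $F'=G'=G$ in~\eqref{eq:inter} and use Lemma~\ref{lem:laws}(1).
\end{proof}

\section{Coordinatisation}\label{sec:ring}

In this section $L$ is an OML with a half. We work inside the union of the chain of Lemma~\ref{lem:tower}. By a \Define{list} we mean a finite or infinite sequence of qubits of the form $q_k$ or $q_k^\op$ in which no index $k$ occurs twice. Two lists are \Define{disjoint} when they have no index in common.

Fix an infinite list $\bs=(s_1,s_2,\dotsc)$, and let $B_k$ be the subalgebra generated by $L$ and $s_1,\dots,s_k$. We abbreviate $\alpha_{s_k}$ and $\df{\ ,\ }_{s_k}$ to $\alpha_k$ and $\df{\ ,\ }_k$. Let $V_\bs$ be the direct limit of the sets
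\[ W(B_0)\to W(B_1)\to W(B_2)\to\dotsb \]
along the maps $F\mapsto\alpha_{k+1}F$. By Lemma~\ref{lem:laws}(5), a word represents the class of $0$ only when it is $0$.

\begin{proposition}\label{prop:group}
The set $V_\bs$ is an abelian group, in which the difference of the classes of $F,G\in W(B_k)$ is the class of $\df{F,G}_{k+1}\in W(B_{k+1})$.
\end{proposition}
\begin{proof}
To lighten the notation we write $1,2,3$ for the indices $k+1,k+2,k+3$. The operation is well defined, because
\[ \df{\alpha_1F,\alpha_1G}_2\ =\ \alpha_1\df{F,G}_2\ =\ \alpha_2\df{F,G}_1 \]
by Lemma~\ref{lem:laws}(2) and~\eqref{eq:move}. Lemma~\ref{lem:laws}(1) gives $x-0=x$ and $x-x=0$. Next, using~\eqref{eq:inter}, then~\eqref{eq:move} over the subalgebra generated by $B_k$ and $s_{k+2}$, and then Lemma~\ref{lem:laws}(2), we find
\begin{align*}
&\alpha_3\df[\big]{\df{F,G}_1,\df{F',G'}_1}_2\\
&\qquad=\ \alpha_3\df[\big]{\df{F,F'}_2,\df{G,G'}_2}_1\\
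&\qquad=\ \alpha_1\df[\big]{\df{F,F'}_2,\df{G,G'}_2}_3\\
&\qquad=\ \df[\big]{\df{\alpha_1F,\alpha_1F'}_2,\df{\alpha_1G,\alpha_1G'}_2}_3.
\end{align*}
In $V_\bs$ this is the interchange law
\[ (x-y)-(x'-y')\ =\ (x-x')-(y-y'). \]
These three laws suffice. Put $\bar y\equiv0-y$ and $x+y\equiv x-\bar y$. Then $\bar{\bar y}=(y-y)-(0-y)=(y-0)-(y-y)=y$. So $0$ is a two-sided unit for $+$, and $x+\bar y=x-y$; in particular $x+\bar x=0$. The interchange law gives $\overline{x-y}=\bar x-\bar y$, and then $(x+y)+(x'+y')=(x+x')+(y+y')$. Taking $x=y'=0$ shows that $+$ is commutative, and taking $x'=0$ that it is associative.
\end{proof}

Let $R$ be the monoid ring of $W(L)$ over the integers, with the zero word identified with $0$. It is a ring with involution. Sending a word to its class defines an additive map $\pi_\bs\colon R\to V_\bs$. We want to divide out its kernel, and for this we need a description that does not depend on $\bs$.

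An \Define{expression} of depth $0$ is a word $F\in W(L)$, and its \Define{value} is $|F|\equiv F$. An expression of depth $k+1$ is a pair $X=(X',X'')$ of expressions of depth $k$, with value $|X|\equiv|X'|-|X''|$. Since $(X,0)$ has the same value as $X$, the values are closed under subtraction, and so every element of $R$ is a value. Given a list $\bq$ whose length is the depth of $X$, we define a word $X_\bq$ by
\[ F_{\emptyset}\equiv F,\qquad(X',X'')_{\bq,r}\equiv\df{X'_\bq,X''_\bq}_r. \]
By Lemma~\ref{lem:laws}(2), multiplying $X_\bq$ on either side by a word whose letters commute with $\bq$ amounts to multiplying each entry of $X$ by that word.

\begin{lemma}\label{lem:ideal}
There is a $*$-ideal $I$ of $R$ such that $I=\ker\pi_\bs$ for every infinite list $\bs$, and
\[ |X|\in I\iff X_\bq=0 \]
for every expression $X$ and every list $\bq$ of matching length.
\end{lemma}
\begin{proof}
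Suppose $|X|=|Y|$. We claim that $X_\bq=0$ iff $Y_\br=0$. First let $\bq$ and $\br$ be disjoint, and choose an infinite list $\bs$ that starts with $\br$ followed by $\bq$. By Proposition~\ref{prop:group} and induction on the depth, $Y_\br$ represents $\pi_\bs(|Y|)$. If $\br$ has length $j$, then an entry $F$ of $X$ is represented in $W(B_j)$ by $\alpha_j\dotsm\alpha_1F$, and so $\alpha_j\dotsm\alpha_1X_\bq$ represents $\pi_\bs(|X|)$. By Lemma~\ref{lem:laws}(5), both $X_\bq=0$ and $Y_\br=0$ are thus equivalent to $\pi_\bs(|X|)=0$. In general we compare both with a third list that is disjoint from $\bq$ and $\br$.

So the displayed condition defines a subset $I$ of $R$. Taking for $\bq$ an initial segment of $\bs$ shows that $I=\ker\pi_\bs$, which is an additive subgroup. It is closed under multiplication by words by Lemma~\ref{lem:laws}(2), and under the involution by Lemma~\ref{lem:laws}(4).
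\end{proof}

\begin{theorem}\label{thm:ring}
Let $L$ be an OML with a half. Then $A\equiv R/I$ is a Rickart $*$-ring, and $L\cong P(A)$.
\end{theorem}
\begin{proof}
Every $p\in L$ gives a projection of $A$. By Lemma~\ref{lem:laws}(3) we have $\pi_\bs(1-p)=\pi_\bs(p^\perp)$, so $1-p=p^\perp$ in $A$. By Lemmas~\ref{lem:ideal} and~\ref{lem:ceil}, we have $p^\perp p'=0$ in $A$ iff $\phi_{p^\perp}(p')=0$, that is, iff $p'\leq p$. So $L\to P(A)$ is an order embedding that preserves complements.

Let $a=|X|$ with $X$ of depth $k$, and take $\bq\equiv(q_1,\dots,q_k)$. Then $X_\bq$ is a word over $L_k$. By Lemma~\ref{lem:laws}(2) and induction, $e_iX_\bq=X_\bq$ for all $i\leq k$. Hence $\ceil{X_\bq}\leq\varepsilon_k$, and Lemma~\ref{lem:tower} gives $\ell\in L$ with
\[ \ceil{X_\bq}\ =\ \ell\wedge\varepsilon_k. \]
We claim that $\ell$ is a ceiling of $a$. Let $b=|Y|$, and choose a list $\br$ for $Y$ that is disjoint from $\bq$. Replace each entry $G$ of $Y$ by the expression obtained from $X$ by multiplying its entries on the left by $G$. This gives an expression $Z$ with $|Z|=ba$, and $Z_{\bq,\br}=Y_\br X_\bq$ by Lemma~\ref{lem:laws}(2). Therefore
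\begin{align*}
ba\in I&\iff Y_\br X_\bq=0&&\text{by Lemma~\ref{lem:ideal}}\\
&\iff Y_\br\,\ell\,e_1\dotsm e_k=0&&\text{by Lemma~\ref{lem:ceil}}\\
&\iff Y_\br\,\ell=0&&\text{by Lemma~\ref{lem:laws}(5)}\\
&\iff b\ell\in I&&\text{by Lemma~\ref{lem:ideal}.}
\end{align*}
So $A$ is a Rickart $*$-ring whose ceilings all lie in $L$. If $a$ is itself a projection of $A$, then $(1-a)\ell=0=(1-\ell)a$, whence $a=\ell$. So $L\to P(A)$ is surjective.
\end{proof}

\section{Three halves}\label{sec:three}

A half is equivalent to its complement only up to a factor that records the angle of the qubit. We first show that this factor is central. Call an element \Define{regular} when it is neither a left nor a right zero divisor.

\begin{lemma}\label{lem:w}
Let $(e,d)$ be a qubit in $P(A)$ for a Rickart $*$-ring $A$, and put $w\equiv de-ed$. Then $w$ is regular, $w^*=-w$, $we=e^\perp w$ and $we^\perp=ew$. The element $\kappa\equiv w^*w=ww^*$ commutes with $w$ and $e$.
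\end{lemma}
\begin{proof}
All but regularity follow from $w=e^\perp de-ede^\perp$. Suppose $wx=0$. Then $e^\perp dex=0$, so $\ceil{dex}\leq e\wedge d=0$. Hence $dex=0$, so $\ceil{ex}\leq e\wedge d^\perp=0$. Thus $ex=0$, and symmetrically $e^\perp x=0$. So $x=0$. For $xw=0$, take adjoints.
\end{proof}

\begin{lemma}\label{lem:central}
If $e$ is a half of $P(A)$ and $d$ is as in Definition~\ref{def:half}, then $\kappa$ is central in $A$.
\end{lemma}
\begin{proof}
Every projection below $e$ is of the form $ye$ with $y$ commuting with $e$ and $d$, so it commutes with $\kappa$.

Since $[0,e]\cong P(A)$, there is a qubit $(f,g)$ in $P(eAe)$. Put $f'\equiv e-f$, and let $x\in f'Af$. By Lemma~\ref{lem:graph} there is a projection $p\leq e$ such that $c\equiv fpf$ is invertible in $fAf$ and $f'pf=xc$. So $\kappa$ commutes with $c$ and $xc$, and hence with $x$. Taking adjoints, $\kappa$ commutes with all of $O\equiv f'Af+fAf'$.

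Now $w'\equiv gf-fg$ lies in $O$ and is regular in $eAe$. If $x\in fAf+f'Af'$, then $w'x\in O$, so $w'(\kappa x-x\kappa)=0$ and thus $\kappa x=x\kappa$. So $\kappa$ commutes with $eAe$. Finally, multiplying by $w$ on one or both sides moves each of $e^\perp Ae$, $eAe^\perp$ and $e^\perp Ae^\perp$ into $eAe$, and we can cancel $w$ in the same way.
\end{proof}

\begin{proposition}\label{prop:infinite}
If an OML $L$ has three halves, then $L\cong P(A)$ for a properly infinite Rickart $*$-ring $A$.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:ring} we may write $L=P(A_0)$. Let $e_1,e_2,e_3$ be the three halves, and let $w_i,\kappa_i$ be the associated elements. The product $\kappa\equiv\kappa_1\kappa_2\kappa_3$ is central, self-adjoint and regular, so $A_0$ embeds in the $*$-ring $A\equiv A_0[\kappa^{-1}]$. The ceiling of $a$ in $A_0$ is a ceiling of $a\kappa^{-n}$ in $A$. So $A$ is a Rickart $*$-ring and $P(A)=L$.

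In $A$, conjugation by $w_i$ is a $*$-automorphism that exchanges $e_i$ and $e_i^\perp$. For $i\neq j$ we have $e_j\leq e_i^\perp$, so conjugation by $w_iw_j$ sends $e_j^\perp$ below $e_i$, which in turn lies below $e_j^\perp$. Hence
\[ g_{ij}\ \equiv\ (w_iw_j)^2(\kappa_i\kappa_j)^{-1} \]
is a unitary with $g_{ij}e_j^\perp g_{ij}^*\leq e_i$.

Let $\{i,j,k\}=\{1,2,3\}$. Then $g_{ij}e_j^\perp+e_j$ is an isometry whose range projection lies below $e_i+e_j=e_k^\perp$. Multiplying it on the left by $g_{ik}$ gives an isometry with range projection below $e_i$. Do this for $i=1$ and $i=2$.
\end{proof}

\section{Geometric series and the norm}\label{sec:norm}

In this section $A$ is a Rickart $*$-ring with $P(A)$ $\omega$-complete, and $s,t\in A$ are isometries with $s^*t=0$. We put $t_n\equiv s^nt$ for $n\geq0$, so that $t_m^*t_n=\delta_{mn}$. We will show that the bounded elements of $A$ form a real C$^*$-algebra. The order and the seminorm are constructed in the usual way (cf.~\cite{berberian,handelman,dmh}).

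\begin{lemma}\label{lem:order}
The ring $A$ is a $\Q$-algebra, and the elements $x^*x$ form the positive cone of a partial order on its self-adjoint elements. Every $a\geq\delta$, with $\delta>0$ rational, is invertible. If $\delta\leq c\leq1$ and $m\neq n$, there is a projection $p\leq t_mt_m^*+t_nt_n^*$ with $t_m^*pt_m=c$.
\end{lemma}
\begin{proof}
We have $x^*x+y^*y=z^*z$ for $z=t_0x+t_1y$, and this vanishes only if $x=y=0$. So we have a partial order. Lemma~\ref{lem:graph}, applied to $t_nxt_m^*$, shows that $1+x^*x$ is invertible, and that its inverse is $t_m^*pt_m$ for a projection $p\leq t_mt_m^*+t_nt_n^*$. In particular the positive integers are invertible. As positive rationals are sums of squares, they preserve the cone, and so each $a\geq\delta$ is invertible. Finally, if $\delta\leq c\leq1$, then $c^{-1}=c^{-1}cc^{-1}\geq0$, and
\[ c^{-1}-1\ =\ (1-c)+(1-c)c^{-1}(1-c)\ \geq\ 0. \]
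So $c=(1+x^*x)^{-1}$ for some $x$.
\end{proof}

Define $\norm{x}\equiv\inf\{\lambda\in\Q_{>0}\,;\ x^*x\leq\lambda^2\}$, and let $M$ be the set of elements with $\norm{x}<\infty$. It contains all projections and isometries.

\begin{lemma}\label{lem:seminorm}
The set $M$ is a $*$-subalgebra of $A$, and $\norm{\cdot}$ is a submultiplicative seminorm on it with $\norm{x^*}=\norm{x}$ and $\norm{x^*x}=\norm{x}^2$. For self-adjoint $h$ we have $\norm{h}=\inf\{\lambda\in\Q_{>0}\,;\ -\lambda\leq h\leq\lambda\}$. The inverse of $1+x^*x$ lies in $M$.
\end{lemma}
\begin{proof}
Submultiplicativity and rational homogeneity are clear. The triangle inequality follows from $x^*y+y^*x\leq\lambda x^*x+\lambda^{-1}y^*y$, which holds for all rational $\lambda>0$. The identities
\begin{align*}
1-xx^*&=(1-xx^*)^2+x(1-x^*x)x^*,\\
2(1\pm h)&=(1\pm h)^2+(1-h^2),\\
2(1-h^2)&=(1+h)(1-h)(1+h)\\&\qquad+(1-h)(1+h)(1-h)
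\end{align*}
show that $x^*x\leq1$ implies $xx^*\leq1$, and that $h^2\leq1$ iff $-1\leq h\leq1$. This gives $\norm{x^*}=\norm{x}$ and the formula for $\norm{h}$, and with it $\norm{x^*x}=\norm{x}^2$. Lastly, conjugating $1\leq(1+x^*x)^2$ by $c\equiv(1+x^*x)^{-1}$ gives $c^2\leq1$.
\end{proof}

It remains to show that $\norm{\cdot}$ is a complete norm. Write $S\equiv s^2$, $u_n\equiv S^nt=t_{2n}$ and $E\equiv\bigvee_nu_nu_n^*$. We think of $S$ as a shift, and of $u_n^*y$ as the $n$th coordinate of $y$. An element with $Ey=y$ is determined by its coordinates. Since $(1-E)Su_n=0$ for all $n$, we have $ESE=SE$.

\begin{lemma}\label{lem:diagonal}
For each bounded sequence of self-adjoint $h_n\in M$ there is a $D\in M$ with $ED=D$ and $u_n^*D=h_nu_n^*$ for all~$n$.
\end{lemma}
\begin{proof}
Choose a rational $\lambda>0$ with $-\lambda\leq h_n\leq\lambda$ for all $n$, and put $c_n\equiv(h_n+2\lambda)/3\lambda$. By Lemma~\ref{lem:order} there are projections
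\[ p_n\ \leq\ g_n\equiv t_{2n}t_{2n}^*+t_{2n+1}t_{2n+1}^* \]
with $u_n^*p_nu_n=c_n$. Let $p\equiv\bigvee_np_n$. As $g_n-p_n$ is orthogonal to every $p_m$, we have $g_np=p_n$. Likewise $g_nE=u_nu_n^*$. Hence $u_n^*EpE=u_n^*p_nE=c_nu_n^*$, and we can take $D\equiv3\lambda EpE-2\lambda E$.
\end{proof}

In~\cite{www} a geometric series is used to define division. We read this in the other direction, and use a division to sum the series $\sum_n2^{-n}u_n$ before we know that series converge.

\begin{lemma}\label{lem:geometric}
There is a $\xi\in M$ with $\xi=t+\frac12S\xi$. Its coordinates are $u_n^*\xi=2^{-n}$.
\end{lemma}
\begin{proof}
For $a\equiv1-\frac12S$ we have
\begin{align*}
a^*a&=\tfrac14+\tfrac12(1-S)^*(1-S),\\
aa^*&=\tfrac14+\tfrac12(1-S)(1-S)^*+\tfrac14(1-SS^*).
\end{align*}
Both are invertible by Lemma~\ref{lem:order}, so $a$ is invertible, and $a^*a\geq\frac14$ gives $\norm{a^{-1}}\leq2$. Take $\xi\equiv a^{-1}t$. Then $u_0^*\xi=1$ and $u_{n+1}^*\xi=\frac12u_n^*\xi$.
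\end{proof}

\begin{proposition}\label{prop:cstar}
$M$ is a properly infinite real Rickart C$^*$-algebra with $P(M)=P(A)$.
\end{proposition}
\begin{proof}
We first rule out infinitesimals, by the shift argument of~\cite{www}. Suppose $\norm{x}=0$ and put $h\equiv x^*x$. Let $D$ belong to the bounded sequence $2^nh$, and put $y\equiv D\xi$. Then $Ey=y$, and every coordinate of $y$ equals $h$. The same is true of $th+Sy$. So $y=th+Sy$, and therefore
\[ y^*y\ =\ h^2+y^*y. \]
Cancelling gives $h^2=0$, so $h=0$ and $x=0$.

Next let $h_n$ be self-adjoint with $\norm{h_n}\leq4^{-n}$, and let $D$ belong to the sequence $4^nh_n$. From $\xi=\sum_{n<N}2^{-n}u_n+2^{-N}S^N\xi$ we obtain
\[ \xi^*D\xi\ =\ \sum_{n<N}h_n\ +\ 2^{-N}\xi^*S^{*N}D\xi. \]
So $\sum_nh_n$ converges to $\xi^*D\xi$. It follows that every Cauchy sequence of self-adjoint elements converges. For arbitrary elements, use that $x=t_0^*\hat xt_1$ for the self-adjoint element $\hat x\equiv t_0xt_1^*+t_1x^*t_0^*$.

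Thus $M$ is a complete normed $\Q$-algebra, and hence a real Banach algebra. By Lemma~\ref{lem:seminorm} it is a real C$^*$-algebra. It contains $s$, $t$ and every projection of $A$, and so in particular the ceiling of each of its elements.
\end{proof}

\section{Measures and complex scalars}\label{sec:measures}

To get from AW$^*$-algebras to von Neumann algebras we must turn measures into linear functionals. We use the following three published results.
\begin{itemize}
\item (Gleason~\cite{gleason}) A non-negative function on the projections of $M_3(\R)$ that is additive on orthogonal pairs extends to a positive linear functional.
\item (Pedersen~\cite{pedersen}) A complex AW$^*$-algebra with a separating family of states that are completely additive on projections is a von Neumann algebra.
\item (Bunce and Wright~\cite{bw93}) An automorphism of the projection lattice of a JBW-algebra without type~I$_2$ summand extends to a Jordan automorphism.
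\end{itemize}
The dilation argument in the next lemma follows Christensen's proof of Gleason's theorem for properly infinite von Neumann algebras~\cite{christensen}. We spell it out because our algebra is not yet known to be one.

\begin{lemma}\label{lem:gleason}
Let $M$ be a properly infinite real AW$^*$-algebra, with $t_n$ as in Section~\ref{sec:norm}, and let $\mu$ be a measure on $P(M)$. Then $p\mapsto\mu(t_0pt_0^*)$ extends to a positive linear functional $\varphi$ on $M_\sa$.
\end{lemma}
\begin{proof}
For simple $a$ with spectral decomposition $\sum_i\lambda_ip_i$, put $\varphi(a)\equiv\sum_i\lambda_i\mu(t_0p_it_0^*)$. Then $\varphi(\beta a+\gamma)=\beta\varphi(a)+\gamma\varphi(1)$ for all $\beta,\gamma\in\R$. Write $e\equiv t_0t_0^*$, and $f\equiv\sum_{i=1}^4t_{k+i}t_{k+i}^*$ for some $k\geq1$. We claim that
\begin{equation}\label{eq:estimate}
|\mu(p)-\varphi(t_0^*pt_0)|\ \leq\ 2\sqrt{\mu(f)}
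\end{equation}
for each projection $p\leq e+f$ for which $t_0^*pt_0$ is simple.

Indeed, let $N$ be the algebra with unit $e+f$ generated by the two projections $e$ and $p$. As $epe$ has finite spectrum, $N$ is finite-dimensional, and so it is a direct sum of copies of $\R$ and $M_2(\R)$. Each copy of $M_2(\R)$ has a minimal projection below $e$, which $t_1t_0^*$ carries to a projection orthogonal to $e+f$. So it is a corner of a copy of $M_3(\R)$ in $M$. By Gleason's theorem $\mu$ agrees on $P(N)$ with a positive linear functional $\psi$, and $\psi(epe)=\varphi(t_0^*pt_0)$. Since $p-epe=fp+epf$, the Cauchy--Schwarz inequality gives~\eqref{eq:estimate}.

Now let $a,b,c$ be simple with $a+b\leq c$. We show that $\varphi(a)+\varphi(b)\leq\varphi(c)$. After translating and rescaling we may assume that $a,b\geq0$ and $c\leq1$. Let $(a_1,\dots,a_4)\equiv(a,\,b,\,c-a-b,\,1-c)$, and
\[ v\equiv\sum_{i=1}^4t_{k+i}\sqrt{a_i}\,t_0^*,\qquad U\equiv v+v^*+f-vv^*. \]
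Then $v^*v=e$, $vv^*\leq f$, $U^*=U$ and $U^2=e+f$. So the $p_i\equiv Ut_{k+i}t_{k+i}^*U$ are orthogonal projections below $e+f$, and $t_0^*p_it_0=a_i$. Applying~\eqref{eq:estimate} to $p_1$, $p_2$ and $p_1+p_2+p_3$ gives
\[ \varphi(a)+\varphi(b)\ \leq\ \varphi(c)+6\sqrt{\mu(f)}, \]
and $\mu(f)\to0$ as $k\to\infty$.

Changing signs gives the opposite inequality when $a+b\geq c$. Hence $|\varphi(a)+\varphi(b)-\varphi(c)|\leq\norm{a+b-c}$ for all simple $a,b,c$. So $\varphi$ extends continuously to $M_\sa$, and the extension is linear and positive.
\end{proof}

\begin{proposition}\label{prop:vn}
A properly infinite real AW$^*$-algebra $M$ is a real von Neumann algebra iff $P(M)$ has enough measures.
\end{proposition}
\begin{proof}
If $M$ is a real von Neumann algebra, then the normal states of its complexification give enough measures.

Conversely, identify $M$ with $M_2(M)$ using Lemma~\ref{lem:cuntz}. The complexification of $M$ is isomorphic to the commutant $N$ of the unitary $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Being the fixed points of an automorphism, $N$ is closed under ceilings and under joins of projections. So it is a complex AW$^*$-algebra with the same joins as $M$. The functionals of Lemma~\ref{lem:gleason}, restricted to $N_\sa$ and extended complex-linearly, are positive and completely additive. They are separating, since each non-zero positive element dominates a positive multiple of a non-zero projection. Now apply Pedersen's theorem.
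\end{proof}

Using an automorphism to detect the complex numbers is an idea of Mayet, who did so for Hilbert lattices~\cite{mayet}.

\begin{proposition}\label{prop:complex}
Let $M$ be a properly infinite real von Neumann algebra, and suppose that $P(M)$ has a quarter turn $\sigma$ about a half $e$. Then $M$ is a complex von Neumann algebra.
\end{proposition}
\begin{proof}
Polar decomposition of the element $w$ of Lemma~\ref{lem:w} shows that $e$ is equivalent to $e^\perp$. So $M=M_2(N)$ with $N=eMe$ and $e=\mathrm{diag}(1,0)$. Since $[0,e]$ also contains a qubit, $N$ is itself an algebra of $2\times2$ matrices, and hence is generated by its self-adjoint elements.

The JBW-algebra $M_\sa$ has no type I$_2$ summand, as $M\cong M_3(M)$. So $\sigma$ extends to a Jordan automorphism. It fixes the diagonal projections, and thus all diagonal elements of $M_\sa$. It therefore preserves the space of off-diagonal elements $\left(\begin{smallmatrix}0&x^*\\x&0\end{smallmatrix}\right)$, where it is given by a map $x\mapsto\tau(x)$. Taking Jordan products with diagonal elements gives $\tau(hx)=h\tau(x)$ and $\tau(xh)=\tau(x)h$ for $h\in N_\sa$. Hence $\tau(x)=zx$ for a central $z\in N$, which is unitary because $\sigma$ preserves squares.

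From $\sigma^4=\mathrm{id}$ we get $z^4=1$, so $c\equiv\frac12(1+z^2)$ is a central projection. The projection $\frac12\left(\begin{smallmatrix}c&c\\c&c\end{smallmatrix}\right)$ is fixed by $\sigma^2$, so it commutes with $e$. This forces $c=0$. Thus $\mathrm{diag}(z,z)$ is a central unitary with square $-1$, which makes $M$ a complex C$^*$-algebra. As such it is a direct summand of its own complexification, and hence a von Neumann algebra.
\end{proof}

\section{Main theorems}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $L$ be an OML.
\begin{enumerate}
\item $L\cong P(M)$ for a properly infinite real Rickart C$^*$-algebra $M$ iff $L$ is $\omega$-complete and has three halves.
\item $L\cong P(M)$ for a properly infinite real AW$^*$-algebra $M$ iff $L$ is complete and has three halves.
\end{enumerate}
\end{theorem}
\begin{proof}
Point~2 follows from point~1. The conditions in point~1 are sufficient by Propositions~\ref{prop:infinite} and~\ref{prop:cstar}.

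Conversely, $P(M)$ is $\omega$-complete, so we can take $u,v$ as in Lemma~\ref{lem:cuntz}. The isometries $v_1\equiv v$, $v_2\equiv uv$ and $v_3\equiv u^2$ have range projections $e_1,e_2,e_3$ with sum $1$. For $\{i,j,k\}=\{1,2,3\}$, the isometry $v_ju^*+v_kv^*$ has range projection $e_i^\perp$. So each $e_i$ is a half by Example~\ref{ex:half}.
\end{proof}

\begin{theorem}\label{thm:vn}
An OML $L$ is the projection lattice of a properly infinite real von Neumann algebra iff it is complete and has three halves and enough measures. It is the projection lattice of a properly infinite complex von Neumann algebra iff in addition it has a quarter turn about some half.
\end{theorem}
\begin{proof}
Combine Theorem~\ref{thm:main} with Propositions~\ref{prop:vn} and~\ref{prop:complex}. In a complex algebra, conjugation by the unitary $e+ie^\perp$ is a quarter turn about $e$.
\end{proof}

\begin{corollary}
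An OML is the projection lattice of a von Neumann algebra iff it is isomorphic to an interval $[0,p]$ of a complete OML with three halves, enough measures, and a quarter turn about some half.
\end{corollary}
\begin{proof}
A corner of a von Neumann algebra is a von Neumann algebra, and every von Neumann algebra $N$ is a corner of the properly infinite algebra $N\mathbin{\overline\otimes}B(\ell^2)$.
\end{proof}

Recall that an OML is \Define{irreducible} when only $0$ and $1$ commute with all its elements.

\begin{corollary}\label{cor:hilbert}
An OML is the lattice of closed subspaces of an infinite-dimensional real, complex or quaternionic Hilbert space iff it is complete and irreducible, and has an atom and three halves.
\end{corollary}
\begin{proof}
The bounded operators on such a space form a properly infinite real AW$^*$-algebra, so the conditions are necessary.

Conversely, write the lattice as $P(M)$ by Theorem~\ref{thm:main}, and let $p$ be an atom. By density of the simple elements, every self-adjoint element of $K\equiv pMp$ is a real multiple of $p$. So $K$ is a real Banach division algebra, and hence the reals, complex numbers or quaternions. The space $H\equiv Mp$ is a Hilbert space over $K$ with inner product $x^*y$. For each projection $q$, the subspace $qH$ is closed and has orthogonal complement $q^\perp H$.

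Given a closed subspace $X$, put $q_X\equiv\bigvee_{x\in X}\ceil{x}$. For $y\in H$ we have $y^*q_X=0$ iff $y\perp X$, so $q_XH=X$. The projection $q_H\neq0$ is invariant under all unitaries of $M$, so it commutes with all projections and equals $1$. Hence $aH=0$ implies $a=0$, and so $qH\subseteq rH$ implies $r^\perp q=0$. Thus $q\mapsto qH$ is an isomorphism onto the lattice of closed subspaces. The vectors $t_np$ are orthonormal, so $H$ is infinite-dimensional.
\end{proof}

\begin{remark}
One half does not suffice in Theorem~\ref{thm:main}. The hyperfinite II$_1$ factor is isomorphic to its own algebra of $2\times2$ matrices, so its projection lattice has a half, but that lattice is modular. Nor can the condition $[0,e]\cong L$ be left out of Definition~\ref{def:half}. Adjoin to the lattice of closed subspaces of $\ell^2$ a new pair $a,a^\perp$, comparable only to $0$ and $1$. The result satisfies all the other hypotheses of Corollary~\ref{cor:hilbert}, but not its conclusion.
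\end{remark}

\section{Conclusion and outlook}\label{sec:conclusion}

We have characterised the projection lattices of properly infinite real AW$^*$-algebras as the complete orthomodular lattices with three halves, and identified those of real and complex von Neumann algebras among them. The hypotheses have separate roles. One half gives addition, three halves give a shift, and countable joins give the real numbers. Modularity, atoms and the covering law are not needed.

Our description of the projection lattices of \emph{finite} von Neumann algebras is less direct, since it refers to a larger lattice. Theorem~\ref{thm:ring} already applies to finite algebras that are isomorphic to their own $2\times2$ matrices, but there is no shift with which to remove infinitesimals. It would be interesting to know what should replace it.

The proof of Theorem~\ref{thm:ring} uses only the chain of Lemma~\ref{lem:tower}. It therefore shows that a logic to which one can adjoin qubits indefinitely, in the sense of that lemma, is the projection lattice of a ring. This bears on the problem of composing quantum logics~\cite{pulmannova}. We do not know whether a fixed finite number of qubits is enough, as a frame of order four is in von Neumann's theorem.

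\end{document}
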